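\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Kc}{K_{\rm c}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\tO}{\tilde{O}}
\newcommand{\dd}{{\rm d}}

\begin{document}
\title{Exact Finite-size Corrections to the Binder Cumulant above the Upper Critical Dimensionality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Above the upper critical dimensionality, the ratio $Q_L=\langle m^2\rangle^2/\langle m^4\rangle$ of a critical Ising system is expected to approach $0.456947\cdots$ with slowly decaying corrections. We determine these corrections rigorously for interactions $r^{-(d+\sigma)}$, in every dimensionality and for every $0<\sigma<\min(2,d/2)$. Throughout the critical window, the first correction to all magnetization moments is a pure temperature shift, given exactly by bulk amplitudes and an Epstein zeta function. At criticality it yields a term $qL^{\sigma-d/2}$ in $Q_L$, with $q>0$ for $d\le4$. For $d\le3$ and $\sigma>d/4$ we also obtain the next term, which equals $q^2L^{2\sigma-d}$ times the universal number $4.341$. No weak-coupling or spread-out assumption is needed.
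\end{abstract}
\maketitle

Renormalization theory makes two predictions for a periodic Ising system above its upper critical dimensionality~\cite{bzj}. The first is that the magnetization $m$ is distributed as in the mean-field model, so that $Q_L=\langle m^2\rangle^2/\langle m^4\rangle$ tends at criticality to $Q=8\pi^2/\Gamma^4(\frac14)=0.456947\cdots$. The second is that the leading deviation from this limit acts as a small shift of the temperature. Early five-dimensional simulations gave values between $0.49$ and $0.50$~\cite{mc5}. Luijten and Bl\"ote~\cite{lb} attributed the discrepancy to corrections to scaling. They recovered $Q$ numerically in the long-range models of Ref.~\cite{fmn}, using fits with several free correction amplitudes. Finite-size corrections have since been studied further in perturbative field theory~\cite{pert}.

Rigorous work has addressed the first prediction. The mean-field limit is proved for weakly coupled hierarchical $|\varphi|^4$ models~\cite{mps}, and at the critical point of the weakly coupled Euclidean model with $d\ge4$ and $\frac32<\sigma\le2$~\cite{park}. For the nearest-neighbor Ising model with $d>4$, the order of the susceptibility and a non-Gaussian magnetization are established at the edge of the critical window~\cite{lps}. The susceptibility profile of long-range models is stated as a conjecture in Ref.~\cite{lpas}. To our knowledge, the leading correction to the limit has not been proved for any of these models.

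In this Letter we prove both predictions for the long-range Ising model, including the amplitude of the shift. We switch on the interactions in order of increasing length, as Hutchcroft did for percolation~\cite{hut}. This gives an exact hierarchy of the Polchinski type~\cite{pol}. The main observation is that the known signs of the Ursell functions allow this hierarchy to be controlled at the actual Ising coupling, and precisely enough to evaluate its one-loop term. The last step uses a Gaussian transformation together with the Lee--Yang theorem, an idea found in Ref.~\cite{cjncw}.

Let $J(x)=|x|^{-d-\sigma}$ for $x\in\Zd\setminus\{0\}$ and $J(0)=0$, where $0<\sigma<\min(2,d/2)$. Spins $S_x=\pm1$ have the Boltzmann weight $\exp[\frac12K\sum_{x,y}J(x-y)S_xS_y]$. On a torus of volume $V=L^d$, all interactions are summed over periodic images, and $m=V^{-1}\sum_xS_x$. On $\Zd$ we take the free-boundary state, and $\Kc$ is the critical coupling. A hat denotes the Fourier transform. We write $U(x_1,\dots,x_{2n})$ for $(-1)^{n-1}$ times the joint cumulant (Ursell function) of $2n$ spins, and $c_n$ for its sum over $x_2,\dots,x_{2n}$. Thus $G(x)=U(0,x)$ is the pair correlation and $\chi=c_1$ the susceptibility. The result involves the amplitudes of the infinite lattice
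\begin{equation}
g=\lim_{K\uparrow\Kc}\frac{c_2}{\chi^4},\qquad
Z=\lim_{K\uparrow\Kc}\frac1{(\Kc-K)\chi},\qquad
A=\Kc\int\frac{1-\cos y_1}{|y|^{d+\sigma}}\,\dd^dy
=\Kc\frac{\pi^{d/2}|\Gamma(-\frac\sigma2)|}{2^\sigma\Gamma(\frac{d+\sigma}2)},
\label{amp}
\end{equation}
and the Epstein zeta function, i.e., the continuation of $\sum_{n\in\Zd\setminus\{0\}}|n|^{-\sigma}$:
\begin{equation}
\zeta_d(\sigma)=\frac{\pi^{\sigma/2}}{\Gamma(\sigma/2)}\int_0^\infty t^{\sigma/2-1}\left[\vartheta(t)^d-1-t^{-d/2}\right]\dd t,
\qquad \vartheta(t)=\sum_{n\in\mathbb Z}e^{-\pi tn^2}.
\label{zeta}
\end{equation}
Let $\mu_n(s)$ be the $2n$th moment of the probability density proportional to $\exp(-sx^2/2-x^4/24)$, and put
\begin{equation}
\lambda=L^{\sigma-d/2},\qquad B=\frac{\zeta_d(\sigma)}{(2\pi)^\sigma A},\qquad
s_L=\sqrt{\frac Vg}\left[Z(\Kc-K)+\frac{gB}2L^{\sigma-d}\right].
\label{sL}
\end{equation}

\emph{Theorem. The limits $g$ and $Z$ exist and are positive and finite. Fix $n\ge1$ and $\tau,\varepsilon>0$. As $L\to\infty$, uniformly in the window $|K-\Kc|\le\tau V^{-1/2}$,}
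\begin{equation}
\frac{\langle m^{2n}\rangle}{\langle m^2\rangle^n}=\frac{\mu_n(s_L)}{\mu_1(s_L)^n}+O(L^\varepsilon E),
\qquad
\sqrt{gV}\,\langle m^2\rangle=\mu_1(s_L)+O\big(L^\varepsilon(E+\lambda^2)\big).
\label{main}
\end{equation}
\emph{Here $E=\lambda^3+\lambda L^{\sigma-2}+V^{-1/2}+\lambda_*$, with $\lambda_*=0$ at $K=\Kc$ and $\lambda_*=\lambda^{d/(d-\sigma)}$ otherwise.}

The shift in $s_L$ is of order $\lambda$, and each term of $E$ is smaller than $\lambda$ by a power of $L$. The proof rests on the following published results.

(i) For any finite zero-field Ising ferromagnet, $U\ge0$~\cite{shl}, and $U$ is nondecreasing in each coupling~\cite{cjn}. Arguments may coincide.

(ii) The tree bound $U(x_1,\dots,x_4)\le2\sum_v\prod_iG(x_i-v)$ holds~\cite{aiz}. In particular $c_2\le2\chi^4$.

(iii) For $0\in\Lambda$ and $x\notin\Lambda$, one has $G(x)\le\sum_{v\in\Lambda,v'\notin\Lambda}\langle S_0S_v\rangle_\Lambda K_{vv'}G(x-v')$, where $K_{vv'}$ are the couplings. For finite range, $\chi<\infty$ therefore implies exponential decay~\cite{simon}. For a product $S_X$ of an even number of spins, the Griffiths and Gaussian inequalities~\cite{newman} give $0\le\langle S_XS_vS_{v'}\rangle-\langle S_X\rangle\langle S_vS_{v'}\rangle\le\sum_{x\in X}G(x-v)$.

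(iv) One has $\Psi(h)\equiv\ln\langle e^{hVm}\rangle=\sum_i\ln(1+h^2/\alpha_i^2)$ with real $\alpha_i$, also when $m$ has a density proportional to $\exp(-am^2-bm^4)$~\cite{ly}. Hence $\Psi'(h)/h$ decreases for $h>0$. For all real $h$, the Taylor remainders of $\Psi$ and $\Psi'$ are bounded by the first omitted term.

(v) As a positive superposition of Yukawa potentials, $J$ is reflection positive. The infrared bound then gives $\sum_xG(x)^2<\infty$ at $\Kc$. Moreover $\chi\asymp(\Kc-K)^{-1}$, and the magnetization at $\Kc$ in a field $h>0$ is at most $Ch^{1/3}$~\cite{af}.

We begin with the exact flow equations on a torus. Let the couplings increase at an even rate $D(x-y)\ge0$, denote the derivative by a dot, and put $j=\hat D(0)$. Differentiating the generating function of the cumulants gives
\begin{equation}
\dot U(X)=\frac12\sum_{v,v'}D(v-v')\Big[\sum_{Y\subset X,\ |Y|\ {\rm odd}}U(v,Y)\,U(v',X\setminus Y)-U(v,v',X)\Big].
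\label{flowU}
\end{equation}
With $z$ standing for $2n-2$ sites, define
\[
F_n(k)=\sum_{x,z}\cos(k\cdot x)\,U(0,x,z),\qquad
\ell_n(k)=\sum_{v,v',x,z}D(v-v')\cos(k\cdot x)\,U(v,v',0,x,z),
\]
and $\Delta_n=c_n-F_n(k)\ge0$. The sites $0$ and $x$ lie either in different factors of the product in Eq.~(\ref{flowU}) or in the same one, so
\begin{equation}
\dot F_n=\sum_{a+b=n+1}\left[\binom{2n-2}{2a-2}\hat D(k)F_aF_b+\binom{2n-2}{2b-1}jF_ac_b\right]-\frac12\ell_n(k).
\label{flowF}
\end{equation}
We write $\ell_n$ for $\ell_n(0)$ and $\|D\|$ for the maximum of $D$. By (i), the loop terms obey
\begin{equation}
|\ell_n(k)|\le\ell_n\le\|D\|c_{n+1},\qquad 0\le\ell_n-\ell_n(k)\le\|D\|\Delta_{n+1}.
\label{loop}
\end{equation}
In terms of $W(x)=\sum_{y,z}U(0,x,y,z)$ and $\nu_n=c_n/\chi^{2n}$, the case $k=0$ reads
\begin{align}
\dot\chi&=j\chi^2-\tfrac12\ell_1,\qquad \ell_1=\sum_xD(x)W(x)=\frac1V\sum_k\hat D(k)F_2(k),\label{flowchi}\\
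\dot\nu_n&=\frac{j\chi^2}2\sum_{\substack{a+b=n+1\\a,b\ge2}}\binom{2n}{2a-1}\nu_a\nu_b+n\frac{\ell_1}\chi\nu_n-\frac{\ell_n}{2\chi^{2n}}\qquad(n\ge2).\label{flownu}
\end{align}
For numbers in $[-1,1]$ one has $1-x_1x_2x_3\le\sum_i(1-x_i)$. Applied to Eq.~(\ref{flowF}), together with Eq.~(\ref{loop}), this yields
\begin{equation}
\dot\Delta_n\le2nj\chi\Delta_n+Cj\sum_{a<n}\Delta_ac_{n+1-a}+C[j-\hat D(k)]\sum_{a+b=n+1}c_ac_b.
\label{flowD}
\end{equation}
On $\Zd$ we shall only need the flow of $G$. When $\chi<\infty$, it follows from the integrated equation in finite boxes by dominated convergence, using (ii).

Now choose a smooth nonincreasing function $\psi$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Replace $J$ by $J_R(x)=J(x)\psi(|x|/R)$, and let the dot denote $R\,\partial/\partial R$. Then $D(x)=KR^{-d-\sigma}\phi(x/R)$, where $\phi\ge0$ is smooth and supported in $\frac12\le|y|\le1$. The omitted interaction has total strength $\kappa=K[\hat J(0)-\hat J_R(0)]$. For large $R$ we have $\kappa\asymp j=-\dot\kappa\asymp R^{-\sigma}$. The support of $\phi$ and Poisson summation give, for $k\in[-\pi,\pi]^d$ and every $p$,
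\begin{equation}
j-\hat D(k)\le\tfrac12jk^2R^2,\qquad
\hat D(k)=KR^{-\sigma}\sum_{n\in\Zd}\hat\phi\big(R(k+2\pi n)\big)=O\big(R^{-\sigma}(R|k|)^{-p}\big).
\label{Dhat}
\end{equation}
Fix a sufficiently small $\eta>0$ and put $R_1=L^{1-\eta}$ and $R_2=L^{1+\eta}$. On $\Zd$, and on the torus for $R\le R_2$,
\begin{equation}
\|D\|\le Cu_RR^{-3\sigma},\qquad u_R\equiv R^{2\sigma-d+d\eta}.
\label{uR}
\end{equation}
The quantity $u_R$ plays the role of the irrelevant field, and $\int^\infty u_R\,\dd R/R<\infty$. The notation $\tO(X)$ means $O(R^{C\eta}X)$, with $C$ depending only on $d$ and $\sigma$. It absorbs logarithms, and we replace $R$ by $L$ in it when $R$ is a power of $L$. The notation $O(L^{-\infty})$ means $O(L^{-p})$ for every $p$. The central quantity is
\begin{equation}
f=\frac1\chi-\kappa,\qquad \dot f=\frac{\ell_1}{2\chi^2}\ge0.
\label{f}
\end{equation}

We first bound the truncated model on $\Zd$, for $\Kc/2\le K<\Kc$. By (ii), $W\le2\chi^2\,G*G$. By (v), the critical value of $G*G(x)$ tends to zero as $|x|\to\infty$. There is thus a fixed $R_0$ such that $\dot f\le j/2$ for $R\ge R_0$. At $R=\infty$, $f$ is the inverse susceptibility of the full model, which is positive. Integration from $R$ to $\infty$ gives $1/\chi\ge\kappa/2$, and then $\dot f\le\|D\|\chi^2\le CR^{\sigma-d}$. Letting $K\uparrow\Kc$, where the full susceptibility diverges, we obtain
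\begin{equation}
\chi\le CR^\sigma\quad(K\le\Kc),\qquad f=O(R^{\sigma-d})\quad(K=\Kc).
\label{bulk}
\end{equation}
It follows that $\ell_1/\chi\le2\|D\|\chi^3\le Cu_R$. For even $p\ge2$, the moments $T_p=\sum_xx_1^pG(x)$ are finite by (iii). From $\dot G\le G*D*G$ and Eq.~(\ref{flowchi}) we find, by induction on $p$, that the derivative of $T_p/\chi^2$ is at most $Cu_RT_p/\chi^2+CR^{p-\sigma}$. Since $p>\sigma$, Gronwall's inequality gives $T_p\le CR^{p-\sigma}\chi^2\le CR^p\chi$, which completes the induction.

These moments allow us to compare the torus with $\Zd$ when $R\le R_1$ and $K\le\Kc$. For any fixed $c>0$ they show that $\sum_{|x|>cL}G(x)=O(L^{-\infty})$ on $\Zd$. The same bound follows on the torus from (iii), with $\Lambda$ a cube of side proportional to $L$. By (ii), it extends to the sum of $U(0,x,y,z)$ over configurations with a site outside $[-L/8,L/8]^d$. For sites inside this cube, continuously switch off the bonds that leave $[-3L/8,3L/8]^d$. By the Gaussian inequality in (iii), this changes the correlations of either system by $O(L^{-\infty})$, and afterwards they coincide. Therefore
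\begin{equation}
\sum_x|G^{\rm torus}-G^{\Zd}|+\sum_{x,y,z}|U^{\rm torus}-U^{\Zd}|(0,x,y,z)=O(L^{-\infty})\qquad(R\le R_1).
\label{comp}
\end{equation}
For $R_1\le R\le R_2$ on the torus at $\Kc$, the monotonicity in Eq.~(\ref{f}) now gives $f\ge-CR_1^{\sigma-d}\ge-\kappa/2$. Further, Eq.~(\ref{flowchi}) with $D=J_R$ gives $0\le-\partial_K\chi^{-1}\le\hat J(0)$, and $V^{-1/2}\ll R_2^{-\sigma}$. Hence on large tori
\begin{equation}
\chi\le CR^\sigma,\quad \ell_1/\chi\le Cu_R\qquad(R_0\le R\le R_2,\ \ \Kc/2\le K\le\Kc+\tau V^{-1/2}).
\label{apriori}
\end{equation}

In this range we can control the whole hierarchy. We claim that
\begin{equation}
\nu_n\le C_nR^{(n-2)\sigma}\quad(n\ge2),\qquad
\Delta_n/\chi^{2n}\le C_nk^2R^{2+(n-2)\sigma}\quad(n\ge1).
\label{hier}
\end{equation}
Drop the last term of Eq.~(\ref{flownu}), which is nonpositive. The resulting inequality and Eq.~(\ref{flowD}) are triangular in $n$. Along the straight path from zero couplings to $KJ_{R_0}$ their coefficients are bounded, which proves Eq.~(\ref{hier}) at $R_0$. For $R\ge R_0$, dividing Eq.~(\ref{flowD}) by $\chi^{2n}$ removes the term $2nj\chi\Delta_n$ and leaves the coefficient $n\ell_1/\chi\le Cu_R$, just as in Eq.~(\ref{flownu}). By induction and Eqs.~(\ref{Dhat}) and (\ref{apriori}), the inhomogeneous terms are bounded by the right-hand sides of Eq.~(\ref{hier}). These are positive powers of $R$, except for $\nu_2$, which has no inhomogeneous term. Gronwall's inequality proves the claim.

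Equations (\ref{loop}), (\ref{uR}) and (\ref{hier}) show that the last two terms of Eq.~(\ref{flownu}) are $O(u_RR^{(n-2)\sigma})$. Writing $\gamma=\nu_2$, we thus have $\dot\gamma=O(u_R)$. Since $\dot\chi=j\chi^2+O(u_R\chi)$, the derivative of $\nu_3-10\gamma^2\chi$ is $O(u_RR^\sigma)$. That of $\nu_4-280\gamma^3\chi^2$ is $56j\chi^2\gamma(\nu_3-10\gamma^2\chi)+O(u_RR^{2\sigma})$. Integration gives
\begin{equation}
\nu_3=10\gamma^2\chi+\tO(1+R^{3\sigma-d}),\qquad
\nu_4=280\gamma^3\chi^2+\tO(R^\sigma+R^{4\sigma-d}).
\label{tree}
\end{equation}

Next we construct the amplitudes. Put $Z_R=-\partial_Kf=\hat J(0)-\sum_xJ_R(x)W(x)/2\chi^2$. As $\dot\chi\ge0$ for every $D$, Eq.~(\ref{flowchi}) implies $W\le2\chi^2$. Equation (\ref{flowU}) with $D=J_R$ and the monotonicity in (i) then give
\[
0\le\partial_KW(x)\le8\hat J(0)\chi^3,\qquad 0\le\partial_Kc_2\le4\hat J(0)\chi c_2.
\]
In particular $0\le\partial_K\ell_1\le\ell_1/K+\|D\|\partial_Kc_2\le C\|D\|\chi^5$, and $\dot Z_R=-\partial_K(\ell_1/2\chi^2)$. Altogether,
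\begin{equation}
|\dot\gamma|+|\dot Z_R|\le Cu_R,\qquad |\partial_K\gamma|+|\partial_KZ_R|\le CR^\sigma.
\label{lip}
\end{equation}
By Eq.~(\ref{comp}), the integrated forms of these bounds hold on $\Zd$ as well. There $\gamma$ and $Z_R$ therefore converge as $R\to\infty$, uniformly on $[\Kc/2,\Kc]$, to continuous functions of $K$. For $K<\Kc$ these are $c_2/\chi^4$ and $-\partial_K\chi^{-1}$ of the full model. So the limits in Eq.~(\ref{amp}) exist, and $Z>0$ by (v). By (iv), the magnetization in a field is at least $\chi h-c_2h^3/6$. Taking $L\to\infty$ and then $R\to\infty$ at $K<\Kc$, and using (v), we get $\chi h-c_2h^3/6\le Ch^{1/3}$. The choice $h=C'\chi^{-3/2}$ with large $C'$ proves $g>0$. Equations (\ref{bulk}), (\ref{comp}) and (\ref{lip}), with $\dot f\le\|D\|\chi^2$, finally give on the torus, for $K=\Kc$ and $R_0\le R\le R_2$,
\begin{equation}
\gamma-g=\tO(R^{2\sigma-d}),\qquad Z_R-Z=\tO(R^{2\sigma-d}),\qquad f=\tO(R^{\sigma-d}),\qquad\chi\asymp R^\sigma.
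\label{crit}
\end{equation}

To evaluate the loop term at $\Kc$ we need its momentum dependence. Define
\[
\omega_R(k)=\Kc[\hat J(0)-\hat J_R(k)],\qquad e(k)=\frac1{F_1(k)}-\omega_R(k),\qquad\gamma(k)=\frac{F_2(k)}{\chi^2F_1(k)^2},
\]
so that $e(0)=f$, $\gamma(0)=\gamma$ and $\kappa\le\omega_R(k)\le C(R^{-\sigma}+|k|^\sigma)$. The tree terms of Eq.~(\ref{flowF}) cancel in the flow of these quantities:
\begin{equation}
\dot e(k)=\frac{\ell_1(k)}{2F_1^2},\qquad
\dot\gamma(k)=-\frac{\ell_2(k)}{2\chi^2F_1^2}+\gamma(k)\left[\frac{\ell_1}\chi+\frac{\ell_1(k)}{F_1}\right].
\label{amput}
\end{equation}
We show that for large $R\le R_2$ and $|k|\le R^{\eta-1}$,
\begin{equation}
e(k)=\tO(R^{-\sigma}\theta_R),\qquad\gamma(k)=g+\tO(\theta_R),\qquad\theta_R\equiv R^{2\sigma-d}+R^{\sigma-2}.
\label{mom}
\end{equation}
Let $\rho$ be the running cutoff and $R'=\min(R,c/|k|)\ge cR^{1-\eta}$. For small $c$, Eq.~(\ref{hier}) gives $F_1\ge\chi/2$ when $\rho\le R'$. In this range Eqs.~(\ref{loop}) and (\ref{hier}) imply
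\[
|\dot e(k)-\dot e(0)|\le Ck^2\rho^{2-\sigma}u_\rho,\qquad|\dot\gamma(k)-\dot\gamma(0)|\le Ck^2\rho^2u_\rho,
\]
while the initial differences at $R_0$ are $O(k^2)$. Integrating and using Eq.~(\ref{crit}), we obtain the bounds (\ref{mom}) at $\rho=R'$. For $R'\le\rho\le R$, as long as $|e(k)|$ stays below half the value of $\kappa$ at $R$, we have $F_1=\tO(R^\sigma)$ and $1/F_1=\tO(R^{-\sigma})$. Equation (\ref{amput}) then gives $\dot e(k)=\tO(R^{\sigma-d})$ and $\dot\gamma(k)=\tO(R^{2\sigma-d})$. The condition on $e(k)$ therefore persists up to $R$, and Eq.~(\ref{mom}) follows.

For these momenta, $F_2(k)/\chi^2=g\,\omega_R(k)^{-2}+\tO(R^{2\sigma}\theta_R)$. They form a fraction $\tO(R^{-d})$ of all momenta. For the other momenta, $\hat D(k)$ is smaller than any power of $R$ by Eq.~(\ref{Dhat}), while $F_2/\chi^2$ and $\omega_R^{-2}$ are $O(R^{2\sigma})$. Because $\dot\omega_R=-\hat D$, Eqs.~(\ref{flowchi}) and (\ref{f}) become
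\begin{equation}
\dot f=\frac g2\dot I_L+\tO(R^{\sigma-d}\theta_R),\qquad I_L(R)=\frac1V\sum_k\frac1{\omega_R(k)}.
\label{oneloop}
\end{equation}
Integrate this on the torus from $R_1$ to $R_2$. By Eq.~(\ref{comp}), its integrated form also holds on $\Zd$, with the corresponding integral $I_\infty$. There we integrate from $R_1$ to $\infty$, where $f=0$. The limit of $I_\infty$ is controlled by $\omega_R\ge\omega/2$, with $\omega\equiv\omega_\infty$.

At $R_1$ the two values of $f$ agree up to $O(L^{-\infty})$. So do $I_L$ and $I_\infty$. Indeed, their difference is the sum of the Fourier coefficients of $1/\omega_{R_1}$ at the nonzero points of $L\Zd$. These decay exponentially on the scale $R_1$, because ${\rm Re}\,\omega_R\ge\kappa-C|{\rm Im}\,k|^2R^{2-\sigma}\ge\kappa/2$ for $|{\rm Im}\,k|\le c/R$. At $R_2$, Eq.~(\ref{Dhat}) gives
\begin{equation}
\Kc[\hat J(k)-\hat J_{R_2}(k)]=\int_{R_2}^\infty\hat D(k)\,\frac{\dd R}R=O(L^{-\infty})
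\label{tail}
\end{equation}
for every nonzero torus momentum. Subtraction of the two integrated equations therefore yields, at $R=R_2$,
\begin{equation}
f=\frac g2\left[\frac1{V\kappa}+B_L\right]+\tO(L^{\sigma-d}\theta_L),\qquad
B_L=\frac1V\sum_{k\ne0}\frac1{\omega(k)}-\int_{[-\pi,\pi]^d}\frac{\dd^dk}{(2\pi)^d\,\omega(k)}.
\label{fR2}
\end{equation}

The lattice sum is evaluated as follows. Integrating the Poisson formula (\ref{Dhat}) over $R$ shows that $\omega$ is smooth away from $2\pi\Zd$, and that $\omega-A|k|^\sigma$ is smooth, even and zero at the origin. The periodic function
\[
P(k)=\frac1{\Gamma(\sigma/2)}\sum_{n\in\Zd}\int_1^\infty t^{\sigma/2-1}e^{-t|k+2\pi n|^2}\,\dd t
\]
differs from $|k|^{-\sigma}$ near the origin by a smooth function. Hence the derivatives of order $p$ of $1/\omega-P/A$ are $O(|k|^{-\xi-p})$, with $\xi=\max(0,2\sigma-2)<d$. Split this difference smoothly into dyadic shells. The region $|k|\le C/L$ contributes $O(L^{\xi-d})$ to $B_L$. By Poisson summation, a larger shell of radius $k_0$ contributes $O(k_0^{d-\xi}(k_0L)^{-p})$, so the total is $O(L^{\xi-d})$. For $P$ itself, the sum minus the integral equals
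\[
\frac1{\Gamma(\sigma/2)}\int_1^\infty t^{\sigma/2-1}\left[\frac{\vartheta(4\pi t/L^2)^d-1}{L^d}-(4\pi t)^{-d/2}\right]\dd t+O(L^{-d}).
\]
Extending the integral to $t=0$ costs $O(L^{-d})$. Comparison with Eq.~(\ref{zeta}) gives
\begin{equation}
B_L=BL^{\sigma-d}+O(L^{-d}+L^{2\sigma-2-d}).
\label{BL}
\end{equation}

To pass from $\Kc$ to another $K$ in the window, we apply Eq.~(\ref{lip}) along a path in the $(R,K)$ plane. Decrease the cutoff from $R_2$ to $R_*=V^{1/(2d-2\sigma)}$, move the coupling to $\Kc$, and use Eq.~(\ref{crit}). Both $R_*^{2\sigma-d}$ and $V^{-1/2}R_*^\sigma$ equal $\lambda^{d/(d-\sigma)}$, which exceeds $\lambda^2$. At $R=R_2$ we thus have
\begin{equation}
\gamma=g+\tO(\lambda^2+\lambda_*),\qquad f(K)=f(\Kc)+Z(\Kc-K)+\tO(V^{-1/2}\lambda_*).
\label{window}
\end{equation}
In particular $f=O(V^{-1/2})$ and $\kappa\chi=1+\tO(\lambda)$. At $\Kc$ the latter improves to $1+\tO(\lambda^2)$.

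It remains to restore the longest bonds; from now on $\chi$, $c_n$, $\kappa$, $f$ and $\Psi$ refer to $R=R_2$. By Eq.~(\ref{tail}) and Parseval's identity, these bonds multiply the weight by $\exp[\frac12\kappa Vm^2+O(L^{-\infty})]$, uniformly in the configuration. We compare the truncated model with a reference variable of density proportional to
\[
\exp\left\{-V\left[\tfrac12(r+\kappa)m^2+\tfrac1{24}g'm^4\right]\right\}.
\]
Up to scale, this is $\exp(-x^2/2-wx^4/24)$ with $w=g'/[V(r+\kappa)^2]$. The cumulants of the latter are smooth in $w\ge0$. Taylor expansion gives, for the absolute values of those of orders $2$ to $10$,
\[
1-\tfrac12w+O(w^2),\quad w+O(w^2),\quad10w^2+O(w^3),\quad280w^3+O(w^4),\quad O(w^4).
\]
By continuity, we can choose $w$ and the scale such that the reference variable has exactly the same $c_1$ and $c_2$ as the truncated model. Then $w=(\gamma\chi^2/V)[1+O(w)]=\tO(\lambda^2)$, and
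\[
g'=\gamma[1+O(w)],\qquad r=f-\frac{\gamma\chi}{2V}+O(w^2/\chi).
\]
The term $\gamma\chi/2V$ cancels the zero-mode term in Eq.~(\ref{fR2}) up to $\tO(V^{-1/2}E)$. With Eqs.~(\ref{BL}) and (\ref{window}) we find
\begin{equation}
s'\equiv r\sqrt{V/g'}=s_L+\tO(E),\qquad g'=g+\tO(\lambda^2+\lambda_*).
\label{sprime}
\end{equation}
The reference variable also obeys Eq.~(\ref{tree}) and $\nu_5=\tO(L^{3\sigma})$.

Multiply both distributions by $\exp(\frac12\kappa Vm^2)$. The first becomes that of the full model, up to a factor $1+O(L^{-\infty})$. For the second, the moments of $(g'V)^{1/4}m$ become exactly $\mu_n(s')$. In either case, add to $m$ an independent centered Gaussian variable of variance $1/(\kappa V)$. The sum $y$ has density proportional to $e^{-H(y)}$, where
\[
H(y)=\tfrac12\kappa Vy^2-\Psi(\kappa y).
\]
Consider first $|y|\le y_0=V^{-1/4}L^\eta$. The term of order $y^{2n}$ in $\Psi$ is $\tO(\nu_nV^{1-n/2})$. The terms $n=1,2$ agree for the two distributions. By Eq.~(\ref{tree}), those with $n=3,4$ differ by $\tO(V^{-1/2}+\lambda^3)$. By (iv), each remainder is bounded by the term $n=5$, which is $\tO(\lambda^3)$. Thus the two functions $H$ differ by $\tO(V^{-1/2}+\lambda^3)$.

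In the same range, (iv) gives for both distributions
\[
\frac{H'(y)}{Vy}=\kappa\chi f+\tfrac16\gamma(\kappa\chi)^4y^2+O(\nu_3y^4)=\left[\tfrac16g+o(1)\right]y^2+O(V^{-1/2}).
\]
Again by (iv), the left-hand side increases with $|y|$, so it exceeds $cy_0^2$ for $|y|\ge y_0$. Therefore the moments of $V^{1/4}y$ are bounded, and the region $|y|>y_0$ contributes $O(L^{-\infty})$ to them. The two sets of moments consequently agree up to $\tO(V^{-1/2}+\lambda^3)$. The moments of $V^{1/4}m$ are recovered from them by the same triangular linear relations in both cases. The coefficients are bounded, since the added variance is $\tO(\lambda)$ on this scale. We conclude that
\[
(g'V)^{n/2}\langle m^{2n}\rangle=\mu_n(s')+\tO(V^{-1/2}+\lambda^3).
\]
Inserting Eq.~(\ref{sprime}) and choosing $\eta$ small compared with $\varepsilon$ proves the Theorem.

We now extract the corrections to $Q_L$. Integration by parts gives $\mu_2=6(1-s\mu_1)$, and differentiation gives $\mu_1'=(\mu_1^2-\mu_2)/2$. With $\mu_1(0)^2=6Q$, these relations yield
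\[
\frac{\mu_1^2}{\mu_2}=Q-(1-2Q)\sqrt{6Q}\,s+\tfrac32(1-8Q+13Q^2)s^2+O(s^3).
\]
At $\Kc$ we have $s_L=\frac12\sqrt g\,B\lambda$, and hence
\begin{align}
Q_L(\Kc)&=Q+qL^{\sigma-d/2}+\frac{1-8Q+13Q^2}{4Q(1-2Q)^2}\,q^2L^{2\sigma-d}+O(L^\varepsilon E),\label{QL}\\
q&=-\frac{1-2Q}2\sqrt{6Qg}\;\frac{\zeta_d(\sigma)}{(2\pi)^\sigma A}.\label{q}
\end{align}
The universal fraction in Eq.~(\ref{QL}) is approximately $4.341$. Its term dominates the error when $d\le3$ and $\sigma>d/4$. Furthermore, the equation $Q_L(K)=Q$ has a solution for large $L$. For small fixed $\tau$, every solution in the window satisfies, for some $\delta>0$,
\begin{equation}
K-\Kc=\left[\frac{gB}{2Z}+O(L^{-\delta})\right]L^{\sigma-d}.
\label{shift}
\end{equation}
This is the shift predicted in Refs.~\cite{bzj,lb}, with its exact amplitude.

The sign follows from $\vartheta(1/t)=\sqrt t\,\vartheta(t)$, which turns Eq.~(\ref{zeta}) into
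\[
\pi^{-\sigma/2}\Gamma(\sigma/2)\,\zeta_d(\sigma)=-\frac2\sigma-\frac2{d-\sigma}+\int_1^\infty\left[t^{\sigma/2-1}+t^{(d-\sigma)/2-1}\right]\left[\vartheta(t)^d-1\right]\dd t.
\]
For $d\le4$ and $t\ge1$ one has $\vartheta^d-1\le10e^{-\pi t}$. The right-hand side is then at most $-2+20\int_1^\infty te^{-\pi t}\dd t<0$. Thus $q>0$: the ratio $Q_L(\Kc)$ approaches $Q$ from above, and $L^{\sigma-d/2}$ is the exact rate.

In the fits of Ref.~\cite{lb} the coefficient of the shift came out very small, and the amplitude of $L^{2\sigma-d}$ was a separate parameter. Equations (\ref{QL}) and (\ref{q}) show that for $d\le4$ the shift never vanishes and ultimately dominates all other corrections. For $d\le3$ and $\sigma>d/4$ it also fixes the amplitude of $L^{2\sigma-d}$. The long-range counterpart of the five-dimensional model proposed there has $\sigma/d=2/5$. For $d\le4$ its excess $Q_L-Q$ is positive and decays only as $V^{-1/10}$. This is the direction of the discrepancy found in Ref.~\cite{mc5}.

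We close with the scope of the result. The Theorem covers every pair $(d,\sigma)$ simulated in Ref.~\cite{lb}, for the pure power law; the couplings used there for $d=2,3$ contain additional, faster decaying terms. It does not cover the marginal case $\sigma=d/2$ or the nearest-neighbor model, because the proof needs both a summable $u_R$ and an interaction that can be switched on at long distances.

\begin{thebibliography}{99}
\bibitem{bzj} E. Br\'ezin and J. Zinn-Justin, Nucl. Phys. B {\bf 257}, 867 (1985).
\bibitem{mc5} K. Binder, Z. Phys. B {\bf 61}, 13 (1985); C. Rickwardt, P. Nielaba and K. Binder, Ann. Phys. (Leipzig) {\bf 3}, 483 (1994).
\bibitem{lb} E. Luijten and H.W.J. Bl\"ote, Phys. Rev. Lett. {\bf 76}, 1557 (1996).
\bibitem{fmn} M.E. Fisher, S.-k. Ma and B.G. Nickel, Phys. Rev. Lett. {\bf 29}, 917 (1972).
\bibitem{pert} X.S. Chen and V. Dohm, Int. J. Mod. Phys. C {\bf 9}, 1007 (1998); E. Luijten, K. Binder and H.W.J. Bl\"ote, Eur. Phys. J. B {\bf 9}, 289 (1999); H. Chamati and N.S. Tonchev, arXiv:cond-mat/0005335.
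\bibitem{mps} E. Michta, J. Park and G. Slade, arXiv:2306.00896.
\bibitem{park} J. Park, arXiv:2511.06321.
\bibitem{lps} Y. Liu, R. Panis and G. Slade, arXiv:2405.17353.
\bibitem{lpas} Y. Liu, J. Park and G. Slade, arXiv:2412.08814.
\bibitem{hut} T. Hutchcroft, {\it Critical long-range percolation I: High effective dimension}, preprint (2025).
\bibitem{pol} J. Polchinski, Nucl. Phys. B {\bf 231}, 269 (1984).
\bibitem{cjncw} F. Camia, J. Jiang and C.M. Newman, arXiv:2111.05146.
\bibitem{shl} S.B. Shlosman, Commun. Math. Phys. {\bf 102}, 679 (1986).
\bibitem{cjn} F. Camia, J. Jiang and C.M. Newman, arXiv:2207.12247, Theorem 1, with the corrected proof in arXiv:2611.09151.
\bibitem{aiz} M. Aizenman, Commun. Math. Phys. {\bf 86}, 1 (1982).
\bibitem{simon} B. Simon, Commun. Math. Phys. {\bf 77}, 111 (1980); E.H. Lieb, {\it ibid.} {\bf 77}, 127 (1980); H. Duminil-Copin and V. Tassion, {\it ibid.} {\bf 343}, 725 (2016).
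\bibitem{newman} C.M. Newman, Z. Wahrsch. Verw. Gebiete {\bf 33}, 75 (1975).
\bibitem{ly} T.D. Lee and C.N. Yang, Phys. Rev. {\bf 87}, 410 (1952); B. Simon and R.B. Griffiths, Commun. Math. Phys. {\bf 33}, 145 (1973); C.M. Newman, {\it ibid.} {\bf 41}, 1 (1975).
\bibitem{af} J. Fr\"ohlich, R. Israel, E.H. Lieb and B. Simon, Commun. Math. Phys. {\bf 62}, 1 (1978); M. Aizenman and R. Graham, Nucl. Phys. B {\bf 225}, 261 (1983); M. Aizenman and R. Fern\'andez, J. Stat. Phys. {\bf 44}, 393 (1986); Lett. Math. Phys. {\bf 16}, 39 (1988).
\end{thebibliography}
\end{document}
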